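\documentclass[a4paper, 12pt]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\newcommand{\s}{\boldsymbol{s}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\numberwithin{equation}{section}

\title{Yamabe metrics and bifurcation for the constant scalar curvature equation along the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

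\maketitle

\begin{abstract}
We prove a dichotomy for Ricci flows consisting of metrics of constant scalar curvature on a closed manifold: either every metric of the flow is a global minimizer for the Yamabe problem, or the constant scalar curvature equation bifurcates infinitely many times along the flow. In particular, a homogeneous metric whose normalized Ricci flow converges to an Einstein metric is a Yamabe metric. This determines the Yamabe constant and all the minimizers for every left-invariant metric on $\mathrm{SU}(2)$, every Berger sphere, and every closed Sasakian $\eta$-Einstein manifold. It also characterizes the compact homogeneous spaces all of whose invariant metrics are Yamabe metrics. Finally, we answer a question of Otoba and Petean. Degeneracy implies bifurcation along canonical variations of Einstein type, but not along general canonical variations.
\end{abstract}

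\section{Introduction}
Let $M^m$ be a closed connected manifold, $m\ge 3$. For a Riemannian metric $g$ with scalar curvature $\s_g$, put
\[
\cS(g)=\Vol(g)^{\frac{2-m}{m}}\int_M\s_g\,d\mu_g,\qquad Y(g)=\inf_{\tilde g\in[g]}\cS(\tilde g).
\]
The Yamabe constant $Y(g)$ is always attained (cf.~Yamabe \cite{Yamabe}, Trudinger \cite{Trudinger}, Aubin \cite{Aubin}, Schoen \cite{Schoen}). The minimizers, called Yamabe metrics, have constant scalar curvature. We say a Yamabe metric is \emph{strict} if its constant multiples are the only Yamabe metrics in its conformal class.

There are few ways to recognize that a given metric of positive constant scalar curvature is a Yamabe metric. This is the case for Einstein metrics (Obata \cite{Obata71}), for metrics close to an Einstein metric other than the round sphere (B\"ohm--Wang--Ziller \cite[Theorem C]{BWZ}), and for metrics satisfying the pointwise comparison condition of Kato \cite{Kato}. Much more is known about local rigidity and bifurcation (e.g.~de Lima--Piccione--Zedda \cite{LPZ}, Bettiol--Piccione \cite{BP1}, \cite{BP2}, Otoba--Petean \cite{OP}). Consider for instance the Berger metrics on an odd-dimensional sphere $S^m$, obtained by multiplying the round metric by $t>0$ along the Hopf circles. They are local minimizers by \cite{BP1}, as are all left-invariant metrics on $\mathrm{SU}(2)$ by Lauret \cite{Lauret}; see also \cite{BLP}. Kato's condition holds for $t\ge m$, while the scalar curvature is positive for $0<t<m+1$. As far as we know, global minimality has remained open for $0<t<m$, $t\ne1$.

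We show that the Ricci flow links the local and the global problem. For a family $\{g(t)\}$ of constant scalar curvature metrics, let $B$ be the set of bifurcation instants and $D\supset B$ the set of degeneracy instants (see Sect.~\ref{sect:setup}).

\begin{theorem}\label{thm:Main}
Let $\{g(t)\}_{t\in I}$ be a Ricci flow on $M$, defined on an open interval $I$ whose right endpoint $T$ is the singular time. Assume that each $g(t)$ has positive constant scalar curvature and is not Einstein.
\begin{enumerate}
\item The difference $\cS(g(t))-Y(g(t))$ is nondecreasing. If $g(t_1)$ is a Yamabe metric, then $g(t)$ is a strict Yamabe metric for every $t<t_1$.
\item $B=D$, and this set has no accumulation point in $I$.
\item Exactly one of the following holds.
\begin{enumerate}[(a)]
\item $\cS(g(t))$ is bounded, $B$ is empty, and every $g(t)$ is a strict Yamabe metric.
\item $\cS(g(t))\to\infty$ as $t\to T$, the set $B$ contains a sequence increasing to $T$, and $g(t)$ is not a Yamabe metric for $t$ near $T$.
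\end{enumerate}
\end{enumerate}
\end{theorem}

The theorem applies to the Ricci flow of any non-Einstein locally homogeneous metric of positive scalar curvature, and to many inhomogeneous Riemannian submersions. No sign condition on the Ricci curvature and no closeness to an Einstein metric is required. We obtain in particular the following.

\begin{theorem}\label{thm:Examples}
Each of the following is a Yamabe metric, and is strict unless it is a round metric on a sphere:
\begin{enumerate}
\item a left-invariant metric on $\mathrm{SU}(2)$, and more generally a locally homogeneous metric on a closed $3$-manifold which is not locally homothetic to $S^2\times\mathbb{R}$;
\item a $G$-invariant metric on $G/H$, where $G$ is a compact connected Lie group and $H$ is a closed, maximal connected subgroup;
\item a Berger metric on $S^{2l+1}$, and more generally a Sasakian $\eta$-Einstein metric on a closed manifold;
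\item the metric $g(t)$ of the canonical variation of $S^{4l+3}\to\mathbb{H}P^l$, $\mathbb{C}P^{2l+1}\to\mathbb{H}P^l$, or $S^{15}\to S^8$, for $t\ge\frac1{2l+3}$, $t\ge\frac1{l+1}$, or $t\ge\frac3{11}$, respectively.
\end{enumerate}
\end{theorem}

Thus the Yamabe constant of the Berger metric with parameter $t$ on $S^m$ is
\[
(m-1)(m+1-t)\,t^{1/m}\Vol(S^m)^{2/m}\qquad\text{for all }t>0.
\]

Otoba--Petean \cite[Sect.~5]{OP} asked whether $B=D$ holds for the canonical variation of a Riemannian submersion with totally geodesic fibers whenever $D$ is discrete. We prove $B=D$ for canonical variations of Einstein type, which consist of Ricci flow lines up to scaling (Theorem \ref{thm:Canonical}). In general the answer is negative (Theorem \ref{thm:Counterexample}).

Sect.~\ref{sect:setup} contains the definitions and the known results that we use. In Sect.~\ref{sect:comparison}, we deduce from Obata's identity that the Yamabe constant cannot grow faster than $\cS(g(t))$. In Sect.~\ref{sect:index}, we study the Morse index and complete the proof of Theorem \ref{thm:Main}. Theorem \ref{thm:Examples} is proved in Sects.~\ref{sect:homogeneous}, \ref{sect:canonical}, which treat homogeneous metrics and canonical variations, respectively.

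\section{A setup for Ricci flows of constant scalar curvature metrics}\label{sect:setup}
We use the notation of \cite{OP}, so that $a_m=\frac{4(m-1)}{m-2}$, $p_m=\frac{2m}{m-2}$, and $-\Delta_g$ is nonnegative. Its eigenvalues, repeated with multiplicity, are $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. We write $Z_g=\Ric_g-\frac{\s_g}{m}g$ for the trace-free Ricci tensor and $d\nu_g=d\mu_g/\Vol(g)$ for the normalized volume measure.

Let $\{g(t)\}_{t\in I}$ be a smooth family of constant scalar curvature metrics, with $I$ an open interval. Following \cite[Definition 2.1]{OP}, we let $B$ be the set of $t_\star\in I$ for which there are $t_j\to t_\star$ and nonconstant positive solutions $u_j$ of
\begin{equation}\label{eq:csc}
-a_m\Delta_{g(t)}u+\s_{g(t)}\left(u-u^{p_m-1}\right)=0
\end{equation}
at $t=t_j$ such that $u_j\to1$ in $C^{2,\alpha}(M)$. By elliptic regularity, a higher H\"older norm gives the same set. We also put
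\begin{align*}
D&=\{t\in I\mid \s_{g(t)}/(m-1)\in\Spec(-\Delta_{g(t)})\setminus\{0\}\},\\
\ind(g)&=\#\{j\ge1\mid\lambda_j(-\Delta_g)<\s_g/(m-1)\}.
\end{align*}
The number $\ind(g)$ is the Morse index of $\cS|_{[g]}$ at $g$, so it vanishes for a Yamabe metric. All these notions are unchanged if each $g(t)$ is multiplied by a constant depending smoothly on $t$.

We shall use the following results.
\begin{enumerate}[(F1)]
\item Every conformal class contains a smooth Yamabe metric, and $Y(g)\le Y(S^m)$, the Yamabe constant of the round sphere \cite{Aubin}, \cite{Schoen}. A metric of nonpositive constant scalar curvature is a strict Yamabe metric by the maximum principle. An Einstein metric is a Yamabe metric, and is strict unless it is a round metric on a sphere \cite{Obata71}.
\item We have $B\subset D$. If $t_1<t_2$ are not in $D$ and $\ind(g(t_1))\ne\ind(g(t_2))$, then $B\cap(t_1,t_2)\neq\emptyset$. See \cite[Proposition 3.1, Theorem 3.3]{LPZ}, where the second statement is derived from Smoller--Wasserman \cite{SW}, and \cite[Sect.~2]{OP} for the agreement of the definitions.
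\item If $\Ric_g\ge\rho g$ for a constant $\rho>0$, then $Y(g)\ge m\rho\Vol(g)^{2/m}$. This follows from $\s_g\ge m\rho$ and the Sobolev inequality of Ilias \cite{Ilias},
\[
m\rho\Big(\int_M|u|^{p_m}d\nu_g\Big)^{2/p_m}\le\int_M\left(a_m|du|^2+m\rho\,u^2\right)d\nu_g .
\]
\item A Ricci flow on $M\times[t_0,T)$, $T<\infty$, extends past $T$ if the function $x\mapsto\int_{t_0}^T|\Ric|(x,t)\,dt$ is finite and continuous on $M$ (He \cite[Theorem 1.2]{He}).
\end{enumerate}

\begin{definition}
A \emph{csc Ricci flow} is a smooth solution $\{g(t)\}_{t\in I}$ of $\partial_tg=-2\Ric_g$ such that each $g(t)$ has positive constant scalar curvature and is not Einstein. It is \emph{maximal} if it cannot be extended past $T=\sup I$ as a Ricci flow.
\end{definition}

For a csc Ricci flow we abbreviate $\s=\s_{g(t)}$, $Z=Z_{g(t)}$, $V=\Vol(g(t))$, and $\cS=\cS(g(t))=\s V^{2/m}$. Hamilton's equations \cite{Hamilton}
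\[
\partial_t\s=\Delta\s+2|\Ric|^2,\qquad\partial_t\,d\mu=-\s\,d\mu
\]
have two consequences which are used throughout. First, $|\Ric|$ and $|Z|$ are positive constants on $M$ for each $t$. Second, the probability measure $\nu=\nu_{g(t)}$ does not depend on $t$. Moreover,
\begin{equation}\label{eq:evolution}
\s'=2|Z|^2+\frac2m\s^2,\qquad V'=-\s V,\qquad \cS'=2V^{2/m}|Z|^2 .
\end{equation}
In particular $(1/\s)'\le-2/m$, so $T$ is finite and
\begin{equation}\label{eq:lifespan}
T-t\le\frac{m}{2\s_{g(t)}}\qquad(t\in I).
\end{equation}
For a function $f$ independent of $t$, we have $\partial_t|df|^2=2\Ric(\nabla f,\nabla f)$, whence
\begin{equation}\label{eq:gradient}
\partial_t\left(V^{2/m}|df|^2\right)=2V^{2/m}Z(\nabla f,\nabla f).
\end{equation}

\section{A monotonicity property of the Yamabe constant}\label{sect:comparison}
The first variation of the Yamabe constant was studied by Anderson \cite{Anderson} and, in the direction of the Ricci flow, by Chang--Lu \cite{CL}. It involves the unknown minimizer. The next lemma gives a sharp upper bound which does not. Identity \eqref{eq:Obata} in its proof is the one underlying Obata's theorem \cite{Obata71}.

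\begin{lemma}\label{lem:key}
Let $g$ be a metric for which $\s_g$ and $|Z_g|$ are constant. Let $u$ be a smooth positive function such that $\int_Mu^{p_m}d\nu_g=1$ and $u^{p_m-2}g$ has constant scalar curvature. Then
\begin{equation}\label{eq:key}
\int_M\left(a_mZ_g(\nabla u,\nabla u)+|Z_g|^2u^2\right)d\nu_g\le|Z_g|^2 .
\end{equation}
The inequality is strict unless $Z_g=0$ or $u\equiv1$.
\end{lemma}

\begin{proof}
Write $u=v^{-(m-2)/2}$ and $\tilde g=u^{p_m-2}g=v^{-2}g$. Put $Z=Z_g$ and $\tilde Z=Z_{\tilde g}$. All norms and covariant derivatives are taken with respect to $g$, and all integrals with respect to $\nu_g$. The conformal transformation law for the Ricci tensor reads
\begin{equation}\label{eq:conformal}
\tilde Z=Z+\frac{m-2}{v}\left(\nabla^2v-\frac{\Delta v}{m}g\right).
\end{equation}
Since both metrics have constant scalar curvature, the contracted Bianchi identity gives $\dv_gZ=0$ and $\dv_{\tilde g}\tilde Z=0$.

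From \eqref{eq:conformal} and $\dv_gZ=0$, we get
\begin{align}
\int v^{2-m}\langle\tilde Z,Z\rangle
&=\int v^{2-m}|Z|^2+(m-2)\int v^{1-m}\langle\nabla^2v,Z\rangle\notag\\
&=\int v^{2-m}|Z|^2+(m-1)(m-2)\int v^{-m}Z(\nabla v,\nabla v).\label{eq:lhs}
\end{align}
As $\nabla u=-\frac{m-2}{2}v^{-m/2}\nabla v$, this is the left hand side of \eqref{eq:key}.

Because $\tilde Z$ is trace-free, $\dv_{\tilde g}\tilde Z=v^m\dv_g(v^{2-m}\tilde Z)$. Hence $v^{2-m}\tilde Z$ is divergence-free for $g$, and \eqref{eq:conformal} yields
\begin{equation}\label{eq:Obata}
0=(m-2)\int v^{2-m}\langle\tilde Z,\nabla^2v\rangle=\int v^{3-m}\langle\tilde Z,\tilde Z-Z\rangle .
\end{equation}
By the Cauchy--Schwarz inequality, it follows that $\int v^{3-m}|\tilde Z|^2\le|Z|^2\int v^{3-m}$. A second application of the same inequality gives
\begin{align*}
\int v^{2-m}\langle\tilde Z,Z\rangle
&\le|Z|\left(\int v^{3-m}|\tilde Z|^2\right)^{1/2}\left(\int v^{1-m}\right)^{1/2}\\
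&\le|Z|^2\left(\int v^{3-m}\right)^{1/2}\left(\int v^{1-m}\right)^{1/2}.
\end{align*}
Now $\nu_g$ is a probability measure, $\int v^{-m}=1$, and $0\le m-3<m-1<m$. By H\"older's inequality, $\int v^{3-m}\le1$ and $\int v^{1-m}\le1$, and the latter inequality is strict unless $v\equiv1$. Together with \eqref{eq:lhs}, this proves the lemma.
\end{proof}

\begin{theorem}\label{thm:Monotonicity}
Along a csc Ricci flow, $\delta(t)=\cS(g(t))-Y(g(t))$ is nondecreasing. If $\delta(t_1)=0$, then $g(t)$ is a strict Yamabe metric for every $t<t_1$.
\end{theorem}

\begin{proof}
The set $\mathcal U=\{u\in C^\infty(M)\mid u>0,\ \int_Mu^{p_m}d\nu=1\}$ does not depend on $t$. For $u\in\mathcal U$, let
\[
J_t(u)=\cS\left(u^{p_m-2}g(t)\right)=V^{2/m}\int_M\left(a_m|du|^2+\s u^2\right)d\nu .
\]
Then $Y(g(t))=\min_{\mathcal U}J_t$ and $\cS(g(t))=J_t(1)$. Since $\s>0$, we have $J_t(u)/J_{t_0}(u)\to1$ as $t\to t_0$, uniformly in $u$. Thus $\delta$ is continuous. By \eqref{eq:evolution} and \eqref{eq:gradient},
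\[
\partial_tJ_t(u)=2V^{2/m}\int_M\left(a_mZ(\nabla u,\nabla u)+|Z|^2u^2\right)d\nu .
\]

Fix $t_0\in I$ and any minimizer $u\in\mathcal U$ of $J_{t_0}$. We have $\delta(t)\ge J_t(1)-J_t(u)$ for all $t$, with equality at $t_0$. The metric $u^{p_m-2}g(t_0)$ has constant scalar curvature, so Lemma \ref{lem:key} implies
\begin{equation}\label{eq:Dini}
\liminf_{t\searrow t_0}\frac{\delta(t)-\delta(t_0)}{t-t_0}\ge\partial_t\big|_{t=t_0}\big(J_t(1)-J_t(u)\big)\ge0 .
\end{equation}
A continuous function whose lower right Dini derivative is everywhere nonnegative is nondecreasing. This shows the first assertion.

If $\delta(t_1)=0$, then $\delta$ vanishes for $t\le t_1$ because $\delta\ge0$. For $t_0<t_1$, the left hand side of \eqref{eq:Dini} is therefore zero, and equality holds in \eqref{eq:key}. Since $Z\ne0$, the minimizer $u$ must be the constant $1$.
\end{proof}

\begin{theorem}\label{thm:Bounded}
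If $\cS$ is bounded along a maximal csc Ricci flow, then every $g(t)$ is a strict Yamabe metric.
\end{theorem}

\begin{proof}
We claim that $\liminf_{t\to T}|Z|/\s=0$. Otherwise $|Z|\ge c\,\s$ on some interval $[t_0,T)$, where $c>0$. By \eqref{eq:evolution}, there is then a constant $C$ such that
\[
|\Ric|\le|Z|+\s\le 2C\,\frac{|Z|^2}{\s}=C(\log\cS)'\qquad\text{on }[t_0,T).
\]
Hence $\int_{t_0}^T|\Ric|\,dt$ is finite, and it is constant on $M$. By (F4), this contradicts maximality.

Choose $t_j\to T$ along which $|Z|/\s\to0$. We have $\Ric\ge(\s/m-|Z|)g$, and the constant $\s/m-|Z|$ is positive at $t_j$ for large $j$. Thus (F3) gives
\[
\delta(t_j)\le m|Z|V^{2/m}\Big|_{t=t_j}=m\,\cS\,\frac{|Z|}{\s}\bigg|_{t=t_j}\longrightarrow0 .
\]
By Theorem \ref{thm:Monotonicity}, $\delta$ vanishes identically and every $g(t)$ is a strict Yamabe metric.
\end{proof}

\section{Growth of the Morse index}\label{sect:index}
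Along a general family, an eigenvalue may touch $\s/(m-1)$ without crossing it, and crossings in opposite directions may cancel (cf.~\cite{LPZ}, \cite{BP1}). Neither happens along the Ricci flow.

\begin{theorem}\label{thm:Crossing}
Let $\{g(t)\}_{t\in I}$ be a csc Ricci flow, $t_\star\in I$, and let $E_0$ be the kernel of $\Delta_{g(t_\star)}+\s_{g(t_\star)}/(m-1)$. Then every $t\ne t_\star$ close to $t_\star$ lies outside $D$, and
\[
\ind(g(t))=\begin{cases}\ind(g(t_\star))&\text{if }t<t_\star,\\ \ind(g(t_\star))+\dim E_0&\text{if }t>t_\star.\end{cases}
\]
Consequently, $B=D$, and $D$ has no accumulation point in $I$.
\end{theorem}

\begin{proof}
On the Hilbert space $X=\{f\in W^{1,2}(M)\mid\int_Mf\,d\nu=0\}$, with a fixed norm $\|\cdot\|$, consider the smooth family of bounded quadratic forms
\[
Q_t(f)=V^{2/m}\int_M\Big(|df|^2-\frac{\s}{m-1}f^2\Big)d\nu .
\]
The index of $Q_t$ is $\ind(g(t))$, and $Q_t$ has nontrivial null space if and only if $t\in D$. By \eqref{eq:evolution} and \eqref{eq:gradient},
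\[
Q_t'(f)=2V^{2/m}\int_M\Big(Z(\nabla f,\nabla f)-\frac{|Z|^2}{m-1}f^2\Big)d\nu .
\]
For $t=t_\star$ and $f\in E_0$, Bochner's formula gives
\[
\int_M\Big(\Big|\nabla^2f-\frac{\Delta f}{m}g\Big|^2+Z(\nabla f,\nabla f)\Big)d\nu
=\int_M\Big(\frac{m-1}{m}(\Delta f)^2-\frac{\s}{m}|df|^2\Big)d\nu=0 .
\]
Hence $\int_MZ(\nabla f,\nabla f)\,d\nu\le0$. Since $|Z|>0$, the form $Q'_{t_\star}$ is negative definite on $E_0$.

Let $X=E_-\oplus E_0\oplus E_+$ be the spectral decomposition according to the sign of $Q_{t_\star}$. There is $c>0$ such that $\pm Q_{t_\star}\ge c\|\cdot\|^2$ on $E_\pm$ and $-Q'_{t_\star}\ge c\|\cdot\|^2$ on $E_0$. For $f_0\in E_0$, $f_\pm\in E_\pm$ and small $\varepsilon>0$, Taylor's formula gives
\[
\pm Q_{t_\star\mp\varepsilon}(f_0+f_\pm)\ge(c-C\varepsilon)\|f_\pm\|^2-C\varepsilon\|f_0\|\|f_\pm\|+(c\varepsilon-C\varepsilon^2)\|f_0\|^2
\]
with $C$ independent of $\varepsilon$. The right hand side is positive definite when $\varepsilon$ is small. Therefore $Q_{t_\star-\varepsilon}$ is negative definite on $E_-$ and positive definite on $E_0\oplus E_+$, while $Q_{t_\star+\varepsilon}$ is negative definite on $E_-\oplus E_0$ and positive definite on $E_+$. Both forms thus have trivial null space and the asserted index. If $t_\star\in D$, then (F2) provides a point of $B\subset D$ in $(t_\star-\varepsilon,t_\star+\varepsilon)$, and this point can only be $t_\star$.
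\end{proof}

We next produce degeneracy instants when $\cS$ is unbounded. For collapsing submersions, they come from the eigenfunctions of the base (cf.~\cite{BP2}, \cite{OP}). In the absence of a base, we use solutions of the heat equation which do not decay before the singular time.

Fix $t_0\in I$. For $t\in[t_0,T)$, let $P_t$ be the operator which maps $f$ to the value at time $t$ of the solution of $\partial_tw=\Delta_{g(t)}w$, $w(t_0)=f$. For $t>t_0$ it has a smooth positive kernel,
\[
P_tf(x)=\int_MK_t(x,y)f(y)\,d\nu(y)
\]
(cf.~Guenther \cite{Guenther}). For each $y$, the function $K_t(\cdot,y)$ solves the heat equation, and $K_t(\cdot,y)\,\nu$ tends to the Dirac mass at $y$ as $t\searrow t_0$. Since $\nu$ does not depend on $t$, we have $\int_MK_t(x,y)\,d\nu(x)=1$. The following lemma is a variant of the entropy estimates of Perelman \cite{Perelman} and Ni \cite{Ni}; see also Hein--Naber \cite{HN}.

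\begin{lemma}\label{lem:kernel}
Along a csc Ricci flow, for all $t\in(t_0,T)$ and $y\in M$,
\[
\int_MK_t(x,y)^2\,d\nu(x)\ge\left(\frac{\cS(g(t_0))}{2\pi e\,m}\right)^{m/2}.
\]
\end{lemma}

\begin{proof}
Put $w=K_t(\cdot,y)$, $\tau=t-t_0$, $V_0=\Vol(g(t_0))$, and
\[
\mathcal H=\int_Mw\log w\,d\nu,\qquad\mathcal I=\int_Mw\,|d\log w|^2\,d\nu=-\int_Mw\,\Delta\log w\,d\nu .
\]
Then $\mathcal H'=-\mathcal I$. In the derivative of $\mathcal I$, the Ricci term of Bochner's formula cancels the variation of the metric, so that
\[
\mathcal I'=-2\int_Mw\,|\nabla^2\log w|^2\,d\nu\le-\frac2m\int_Mw\,(\Delta\log w)^2\,d\nu\le-\frac2m\mathcal I^2 .
\]
It follows that $\mathcal I\le m/(2\tau)$. Hence $\mathcal H+\frac m2\log(4\pi\tau)$ is nondecreasing.

We estimate this quantity as $\tau\to0$. Take $\phi\in C^\infty(M)$ which is positive away from $y$ and agrees near $y$ with the squared $g(t_0)$-distance from $y$. Then $\int\phi w\,d\nu\to0$ and $\frac{d}{dt}\int\phi w\,d\nu=\int w\,\Delta_{g(t)}\phi\,d\nu\to2m$. Thus
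\[
\int_M\frac{\phi}{4\tau}\,w\,d\nu=\frac m2+o(1),\qquad
\int_Me^{-\phi/4\tau}d\nu=(1+o(1))\frac{(4\pi\tau)^{m/2}}{V_0},
\]
where the second integral is evaluated in normal coordinates. Jensen's inequality for the probability measure $w\,d\nu$ gives
\[
\mathcal H\ge-\int_M\frac{\phi}{4\tau}\,w\,d\nu-\log\int_Me^{-\phi/4\tau}d\nu=\log V_0-\frac m2\log(4\pi e\tau)+o(1).
\]
By monotonicity, $e^{\mathcal H}\ge V_0(4\pi e\tau)^{-m/2}$ for all $t\in(t_0,T)$. Finally, $\int w^2d\nu\ge e^{\mathcal H}$ by Jensen's inequality, and $\tau\le m/(2\s_{g(t_0)})$ by \eqref{eq:lifespan}.
\end{proof}

\begin{theorem}\label{thm:Unbounded}
Suppose $\cS$ is unbounded along a csc Ricci flow. Then each eigenvalue $\lambda_j(-\Delta_{g(t)})$ stays bounded as $t\to T$, and $\ind(g(t))\to\infty$.
\end{theorem}

\begin{proof}
As $\cS$ is positive and increasing, it tends to $\infty$ as $t\to T$. Given $j\ge1$, choose $t_0$ so that the lower bound in Lemma \ref{lem:kernel} is at least $j+1$. For smooth $f$,
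\[
\frac{d}{dt}\int_M(P_tf)^2d\nu=-2\int_M|dP_tf|^2d\nu,\qquad
\frac{d}{dt}\int_M|dP_tf|^2d\nu=-2\int_M|\nabla^2P_tf|^2d\nu ,
\]
so both integrals are nonincreasing. In particular,
\[
\beta(f)=\lim_{t\to T}\int_M(P_tf)^2d\nu
\]
defines a quadratic form with $0\le\beta(f)\le\int_Mf^2d\nu$.

Let $\{e_i\}_{i\ge1}$ be an orthonormal basis of $L^2(\nu)$ consisting of smooth functions. For $t\in(t_0,T)$, Parseval's identity and Lemma \ref{lem:kernel} give
\[
j+1\le\int_M\int_MK_t(x,y)^2\,d\nu(x)\,d\nu(y)=\sum_i\int_M(P_te_i)^2d\nu<\infty .
\]
Each term of the sum is nonincreasing in $t$, so $\sum_i\beta(e_i)\ge j+1$ by dominated convergence. For large $r$, the matrix of $\beta$ on the span of $e_1,\dots,e_r$ therefore has trace greater than $j$. Its eigenvalues lie in $[0,1]$, so its rank is at least $j+1$. Hence $\beta$ is positive definite on some subspace $W\subset C^\infty(M)$ of dimension $j+1$.

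Since $W$ is finite-dimensional, there is a constant $C$ such that
\[
\int_M|dP_tf|_{g(t)}^2\,d\nu\le\int_M|df|_{g(t_0)}^2\,d\nu\le C\beta(f)\le C\int_M(P_tf)^2d\nu
\]
for all $f\in W$ and $t\in[t_0,T)$. The last inequality also shows that $P_t$ is injective on $W$. By the min-max principle, $\lambda_j(-\Delta_{g(t)})\le C$ on $[t_0,T)$. On the other hand, $\s=\cS V^{-2/m}\to\infty$ because $V$ is decreasing. Thus $\ind(g(t))\ge j$ for $t$ near $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Statements 1 and 2 are contained in Theorems \ref{thm:Monotonicity} and \ref{thm:Crossing}. If $\cS$ is bounded, then every $g(t)$ is a strict Yamabe metric by Theorem \ref{thm:Bounded}. The index then vanishes identically, and Theorem \ref{thm:Crossing} shows that $B=D=\emptyset$. If $\cS$ is unbounded, then the index tends to $\infty$ by Theorem \ref{thm:Unbounded}. It is locally constant outside $D$, so $D=B$ accumulates at $T$. By (F1), $g(t)$ is not a Yamabe metric once $\cS(g(t))>Y(S^m)$.
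\end{proof}

\section{Homogeneous metrics}\label{sect:homogeneous}
Let $g$ be a locally homogeneous metric on $M$. The isometry group of the universal cover acts transitively (Singer \cite{Singer}) and contains the deck transformations. The metrics invariant under this group descend to $M$ and form an open cone in a finite-dimensional vector space. On this cone the Ricci flow is an ordinary differential equation.

Suppose $\s_g>0$ and $g$ is not Einstein. Solve the equation with $g(0)=g$ for a short negative time and for all positive times for which the solution exists. The scalar curvature stays positive. By uniqueness for ordinary differential equations, no $g(t)$ is Einstein. If the flow extended smoothly past its final time, then the metric at that time would belong to the cone and the solution could be continued. We have thus obtained a maximal csc Ricci flow through $g$. Theorem \ref{thm:Main} and (F1) yield the following.

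\begin{corollary}\label{cor:Homogeneous}
Let $g$ be a locally homogeneous metric on $M$. Assume that $\cS$ is bounded from above along the Ricci flow starting at $g$, as is the case if the normalized flow converges to an Einstein metric. Then $g$ is a Yamabe metric, and it is strict unless it is a round metric on a sphere.
\end{corollary}

\begin{theorem}\label{thm:HomogeneousSpace}
Let $M=G/H$, where $G$ is a compact connected Lie group. The following are equivalent:
\begin{enumerate}
\item Every $G$-invariant metric is a Yamabe metric.
\item Every $G$-invariant metric satisfies $\lambda_1(-\Delta_g)\ge\s_g/(m-1)$.
\item $\cS$ is bounded from above on the set of $G$-invariant metrics.
\end{enumerate}
In this case, every $G$-invariant metric other than a round metric on a sphere is a strict Yamabe metric.
\end{theorem}

\begin{proof}
The first condition implies the second because Yamabe metrics have index zero, and it implies the third by (F1). Conversely, assume the second or the third condition. By (F1), it suffices to consider a non-Einstein invariant metric $g$ with $\s_g>0$. The Ricci flow of $g$ consists of $G$-invariant metrics. Along it $\cS$ is bounded, either by Theorem \ref{thm:Unbounded} or by assumption. Corollary \ref{cor:Homogeneous} completes the proof.
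\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Examples}, statements 1 and 2]
By Milnor \cite[Sect.~4]{Milnor}, a left-invariant metric $g$ on $\mathrm{SU}(2)$ has a left-invariant orthonormal frame with $[e_2,e_3]=c_1e_1$, $[e_3,e_1]=c_2e_2$, $[e_1,e_2]=c_3e_3$, where $0<c_1\le c_2\le c_3$. In these terms,
\[
\s_g=2c_1c_2-\tfrac12(c_3-c_1-c_2)^2\le2(c_1c_2c_3)^{2/3},\qquad\Vol(g)=\frac{16\pi^2}{c_1c_2c_3}.
\]
Hence $\cS$ is bounded from above on the left-invariant metrics. Corollary \ref{cor:Homogeneous} therefore applies to these metrics and to all their Riemannian quotients.

A simply connected homogeneous $3$-manifold is either homothetic to $S^2\times\mathbb R$ or isometric to a Lie group with a left-invariant metric (cf.~Meeks--P\'erez \cite[Theorem 2.4]{MP}). Among these groups, only $\mathrm{SU}(2)$ has left-invariant metrics of positive scalar curvature \cite[Sects.~3, 4]{Milnor}. The other groups are covered by (F1), and statement 1 follows.

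If $H$ is a maximal connected subgroup of $G$, then $\cS$ is bounded from above on the $G$-invariant metrics on $G/H$ by Wang--Ziller \cite[Theorem 2.2]{WZ}. Statement 2 now follows from Theorem \ref{thm:HomogeneousSpace}.
\end{proof}

\section{Canonical variations}\label{sect:canonical}
In this section, $t\in(0,\infty)$ denotes the parameter of the canonical variation
\[
(F^k,t\hat g)\to(M^m,g(t))\xrightarrow{\varphi}(N^n,h),\qquad k,n\ge1,
\]
of a Riemannian submersion with totally geodesic fibers, and $A$ is O'Neill's integrability tensor for $g(1)$.

\begin{definition}
The canonical variation is \emph{of Einstein type} if $\Ric_{\hat g}$ and $\Ric_h$ are constant multiples of $\hat g$ and $h$, and if the Ricci endomorphism of $g(1)$ acts as a constant on the vertical distribution and as a constant on the horizontal distribution.
\end{definition}

In this case, it follows from Besse \cite[Proposition 9.70]{Besse} that $|A|$ is constant and that the Ricci endomorphism of $g(t)$ acts on the two distributions as
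\[
\rho_{\mathrm{ver}}(t)=\frac{\s_{\hat g}}{kt}+\frac{t|A|^2}{k},\qquad\rho_{\mathrm{hor}}(t)=\frac{\s_h-2t|A|^2}{n}.
\]
Hence $\s_{g(t)}=\s_h+\s_{\hat g}/t-t|A|^2$, and $g(t)$ is Einstein exactly at the positive roots of
\[
q(t)=t\left(\rho_{\mathrm{ver}}(t)-\rho_{\mathrm{hor}}(t)\right)=\frac{\s_{\hat g}}{k}-\frac{\s_h}{n}\,t+\Big(\frac1k+\frac2n\Big)|A|^2t^2 .
\]
A family $\tau\mapsto c(\tau)g(t(\tau))$ is a Ricci flow if and only if
\begin{equation}\label{eq:ODE}
\frac{dc}{d\tau}=-2\rho_{\mathrm{hor}}(t),\qquad c\,\frac{dt}{d\tau}=-2q(t).
\end{equation}
On an interval where $q\neq0$, we can solve \eqref{eq:ODE} with $t$ as the independent variable, by integrating $d\log c/dt=\rho_{\mathrm{hor}}/q$ and $d\tau/dt=-c/(2q)$. Up to scaling and reparametrization, the metrics $g(t)$ on such an interval thus form a single Ricci flow line. As in Sect.~\ref{sect:homogeneous}, a solution of \eqref{eq:ODE} gives a maximal csc Ricci flow through $g(t)$ whenever $\s_{g(t)}>0$ and $q(t)\ne0$.

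\begin{theorem}\label{thm:Canonical}
For a canonical variation of Einstein type, $B=D$.

Assume moreover that $|A|>0$ and that $q$ has a positive root, and let $t_E$ be the smallest one. Then there is $t_Y\in[0,t_E]$ such that $g(t)$ is a Yamabe metric if and only if $t\ge t_Y$. For $t>t_Y$, it is strict unless it is a round metric on a sphere. Also, $t_Y=0$ if and only if $\s_{\hat g}\le0$.
\end{theorem}

\begin{remark}\label{rem:foliation}
The curvature formulas above are local. Hence the theorem and its proof remain valid for a Riemannian foliation of $M$ with totally geodesic leaves, with $h$ the transverse metric.
\end{remark}

\begin{proof}
Let $t_\star\in D$, so that $\s_{g(t_\star)}>0$. If $q(t_\star)\ne0$, then $t_\star\in B$ by Theorem \ref{thm:Crossing}. If $q(t_\star)=0$, then $g(t_\star)$ is Einstein and $\s_{g(t_\star)}/(m-1)$ is an eigenvalue. By the Lichnerowicz--Obata theorem \cite{Obata62}, $(M,g(t_\star))$ is a round sphere. Its nonisometric conformal transformations near the identity give nonconstant solutions of \eqref{eq:csc} near $1$, so $t_\star\in B$ again.

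We turn to the second part. By (F1), we need only consider parameters $t_0$ with $\s_{g(t_0)}>0$ and $q(t_0)\ne0$. Let $t(\tau)$ come from the solution of \eqref{eq:ODE} with $t(0)=t_0$. It cannot reach a root of $q$, and it decreases when it lies beyond the largest root, since $|A|>0$. If $t_0>t_E$, then $t(\tau)$ therefore stays in a compact subinterval of $(0,\infty)$ for $\tau\ge0$. As $\cS$ is scale invariant, it is bounded along the flow. Hence $g(t_0)$ is a strict Yamabe metric by Theorem \ref{thm:Bounded}.

If $\s_{\hat g}\le0$, then $q<0$ on $(0,t_E)$ by strict convexity. For $t_0<t_E$, the function $t(\tau)$ then stays in $[t_0,t_E]$, and the same argument applies. Thus $t_Y=0$.

If $\s_{\hat g}>0$, then $q>0$ on $(0,t_E)$, and the Ricci flow traverses this interval in the decreasing direction. By Theorem \ref{thm:Monotonicity}, if $t_1<t_0<t_E$ and $g(t_1)$ is a Yamabe metric, then $g(t_0)$ is a strict Yamabe metric. The set of parameters of Yamabe metrics is closed in $(0,\infty)$, since it is defined by the inequalities $\cS(g(t))\le\cS(e^{2f}g(t))$, $f\in C^\infty(M)$. It contains no small $t$, because $\cS(g(t))=\Vol(g(1))^{2/m}t^{k/m}\s_{g(t)}\to\infty$ as $t\to0$. This set is therefore an interval $[t_Y,\infty)$ with $0<t_Y\le t_E$.
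\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Examples}, statements 3 and 4]
The Hopf fibrations are of Einstein type, with the following data (cf.~\cite[Chapter 9]{Besse}).
\[
\begin{array}{l|ccccc|l}
 & k & n & \s_{\hat g} & \s_h & |A|^2 & q(t)\\ \hline
S^{2l+1}\to\mathbb CP^l & 1 & 2l & 0 & 4l(l+1) & 2l & (2l+2)\,t\,(t-1)\\
S^{4l+3}\to\mathbb HP^l & 3 & 4l & 6 & 16l(l+2) & 12l & 2(t-1)((2l+3)t-1)\\
\mathbb CP^{2l+1}\to\mathbb HP^l & 2 & 4l & 8 & 16l(l+2) & 8l & 4(t-1)((l+1)t-1)\\
S^{15}\to S^8 & 7 & 8 & 42 & 224 & 56 & 2(t-1)(11t-3)
\end{array}
\]
Theorem \ref{thm:Canonical} gives the assertion on Berger metrics as well as statement 4.

Now let $(M^{2l+1},g)$ be Sasakian $\eta$-Einstein, that is, $\Ric_g=\alpha g+(2l-\alpha)\,\eta\otimes\eta$ for a constant $\alpha$. The Reeb foliation is of Einstein type with $k=1$, $\s_{\hat g}=0$, $|A|^2=2l$, and $\s_h=2l(\alpha+2)$. By (F1), we may assume that $\s_g=2l(\alpha+1)$ is positive. Then $q(t)=t\left((2l+2)t-\alpha-2\right)$ has a positive root, and we conclude by Theorem \ref{thm:Canonical} and Remark \ref{rem:foliation}.
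\end{proof}

The equality $B=D$ can fail for a canonical variation which is not of Einstein type, even under all the hypotheses of \cite[Theorem 1.1]{OP}.

\begin{theorem}\label{thm:Counterexample}
Let $S^7$ be the unit sphere, and give $S^5$ the round metric of sectional curvature $8/5$. Consider the canonical variation of
\[
S^3\to S^7\times S^5\to S^4(\tfrac12)\times S^5,
\]
the product of the Hopf fibration with the identity of $S^5$. Then $D$ is discrete and $3/2\in D\setminus B$.
\end{theorem}

\begin{proof}
Since $|A|>0$, the set $D$ is discrete by \cite[Proposition 5.1]{OP}. The factor $S^5$ has scalar curvature $32$ and first nonzero eigenvalue $8$. We have $m=12$ and
\[
\sigma_t:=\frac{\s_{g(t)}}{m-1}=\frac{80+6/t-12t}{11},\qquad\sigma_{3/2}=6 .
\]
The measure $\nu=\nu_{g(t)}$ does not depend on $t$. Put $L_t=-\Delta_{g(t)}-\sigma_t$.

The space of spherical harmonics of degree $j$ on $S^7$ is invariant under $-\Delta_{g(t)}$, and the eigenvalues on it have the form
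\[
j(j+6)+(t^{-1}-1)\,i(i+2),\qquad0\le i\le j
\]
(cf.~\cite{BBB}, \cite{BP1}). Here $i(i+2)$ is an eigenvalue of the fiber, and $i\le j$ because the fibers are great spheres. For $t=3/2$ and $j\ge2$, these numbers are at least $(2j^2+16j)/3\ge40/3$. On the space $E_0$ of linear functions on $S^7\subset\mathbb R^8$ we have $i=j=1$, so $L_t$ acts on $E_0$ as multiplication by
\begin{equation}\label{eq:touch}
4+\frac3t-\sigma_t=\frac{3(2t-3)^2}{11t}\ge0 .
\end{equation}
It follows that $\ker L_{3/2}=E_0$, and in particular $3/2\in D$.

For $u=1+w$, equation \eqref{eq:csc} becomes
\begin{equation}\label{eq:w}
L_tw=\sigma_tR(w),\qquad R(w)=\tfrac52\left((1+w)^{7/5}-1-\tfrac75w\right)=\tfrac7{10}w^2-\tfrac7{50}w^3+O(w^4).
\end{equation}
Suppose $3/2\in B$. Then \eqref{eq:w} has solutions $(t,w)$ with $w\ne0$ arbitrarily close to $(3/2,0)$. Write $w=f+\psi$ with $f\in E_0$ and $\psi\perp E_0$ in $L^2(\nu)$. The operator $L_t$ preserves this decomposition, and on $E_0^\perp$ it has an inverse $C^{0,\alpha}\to C^{2,\alpha}$ which is bounded uniformly for $t$ near $3/2$. Projecting \eqref{eq:w} to $E_0^\perp$, we obtain $\|\psi\|\le C\|w\|^2$ in the $C^{2,\alpha}$ norm. For small $w$ this implies $\|\psi\|\le C'\|f\|^2$, so $f\neq0$.

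Write $f=\varepsilon x$, where $\varepsilon>0$ and $x$ is the inner product with a unit vector of $\mathbb R^8$. Since $x^2\perp E_0$ by parity, the projected equation gives
\[
\psi=\tfrac7{10}\varepsilon^2\sigma_tL_t^{-1}(x^2)+O(\varepsilon^3).
\]
Now multiply \eqref{eq:w} by $f$ and integrate. By \eqref{eq:touch} and $\int x^3d\nu=0$,
\begin{equation}\label{eq:quartic}
0\le\int_MR(w)f\,d\nu=\frac{7\varepsilon^4}{50}\left(7\int_Mx^2\,\sigma_tL_t^{-1}(x^2)\,d\nu-\int_Mx^4\,d\nu\right)+O(\varepsilon^5).
\end{equation}
We have $\int x^2d\nu=\frac18$ and $\int x^4d\nu=\frac3{80}$. Thus $x^2-\frac18$ is a spherical harmonic of degree two with squared norm $\frac7{320}$. At $t=3/2$, the operator $\sigma_tL_t^{-1}$ equals $-1$ on the constants, and its eigenvalues on the harmonics of degree two are at most $6/(\frac{40}3-6)=\frac9{11}$. At $t=3/2$, the expression in parentheses in \eqref{eq:quartic} is therefore at most
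\[
7\left(-\frac1{64}+\frac9{11}\cdot\frac7{320}\right)-\frac3{80}=-\frac{19}{880}.
\]
By continuity, it stays below a negative constant for all $x$ and all $t$ near $3/2$. This contradicts \eqref{eq:quartic} for small $\varepsilon$.
\end{proof}

We close with two questions that are not settled here. Our uniqueness statements concern minimizers, and we do not know whether, in case (a) of Theorem \ref{thm:Main}, the class $[g(t)]$ can contain a nonminimizing metric of constant scalar curvature. Also, Theorem \ref{thm:Canonical} does not give the value of $t_Y$ when $\s_{\hat g}>0$. For $S^7\to S^4$ it shows $t_Y\le1/5$, while the eigenvalue $16$ of the base shows $t_Y\ge(3\sqrt2-4)/2$.

\end{document}
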